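\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\newcommand{\FF}{\mathbb F}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\an}{\mathrm{an}}

\begin{document}
\title{Unions of basic closed semi-algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Abstract: We determine the growth of Br\"ocker's invariant $\bar t(n)$
over the real numbers. This is the least number such that every closed
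semi-algebraic set of dimension $n$ is a union of that many basic closed
sets, with no restriction on degrees. We show that
$\bar t(n)=2^{n^2/2+O(n)}$. The lower bound holds already for compact
subsets of $\RR^{n+1}$, and even if real analytic inequalities are
allowed.
\smallskip

\section{Introduction}\label{sect:introduction}

A subset of $\RR^N$ is basic closed (see Definition~\ref{def:basic}) if
it is the solution set of finitely many non-strict polynomial
inequalities. By the finiteness theorem \cite[Theorem~2.7.2]{BCR}, a
classical consequence of Thom's lemma, every closed semi-algebraic set
is a finite union of basic closed sets. The representation that comes
from the proof grows with the number and the degrees of the polynomials
one starts with.

Br\"ocker discovered that if the degrees in the new representation are
unrestricted, then its size can be bounded in terms of the dimension
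alone \cite{Br84a,Br84b,Br91}. Two numbers are involved: the number of
inequalities in each basic set, and the number of basic sets. The first
is known exactly. By the theorem of Br\"ocker and Scheiderer \cite{Sch},
a basic closed subset of an $n$-dimensional real algebraic set can be
cut out by $n(n+1)/2$ inequalities, and this is sharp. The second
number is denoted $\bar t(n)$, and much less has been known about it.

\begin{question}\label{qu:main}
Consider closed semi-algebraic sets of dimension at most $n$.
\begin{enumerate}
\item[(i)] Is each of them a union of $2^{O(n)}$ basic closed sets?
\item[(ii)] How fast does $\bar t(n)$ grow?
\end{enumerate}
\end{question}

Upper bounds for the number of basic sets are given in \cite{Br91} and
in \cite[Chapters~IV--VI]{ABR}; see also \cite{Mar}. They rest on
describing a set by the signature of a quadratic form of exponentially
large dimension, and they are at least doubly exponential in $n$. In the
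other direction, the standard obstruction to being basic is a fan of
orderings. In dimension $n$ a fan has at most $2^n$ elements, and we know
of no earlier lower bound that grows faster than exponentially.
Constructive work on the Br\"ocker--Scheiderer theorem, such as
\cite{Ave}, concerns the description of a single basic set.

In Section~\ref{subsect:trees} we answer Question~\ref{qu:main}(i) in the
negative, by constructing compact sets of dimension at most $n$ that need
at least $2^{(n-1)(n-2)/2}$ pieces: see Theorem~\ref{thm:lower}.

In Section~\ref{subsect:arrangements} we show that $2^{n(n+5)/2}$ pieces
always suffice: see Theorem~\ref{thm:upper}. Together these give
\[
\log_2\bar t(n)=\tfrac12n^2+O(n),
\]
which answers Question~\ref{qu:main}(ii). The same estimate holds if one
considers only subsets of $\RR^n$ (Corollary~\ref{cor:main}).

Both bounds are products with one factor of order $2^k$ for each
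dimension $k\le n$, but the proofs have little in common. The lower
bound is elementary. Placing obstructions on a chain of subvarieties,
one in each dimension, is an idea from Scheiderer's proof that $n(n+1)/2$
is sharp \cite{Sch}. We use a tree of subvarieties instead of a chain,
each ramified over the preceding one, so that the costs multiply. At
each node we use the bound on rectangles for the inner product modulo~$2$
that is familiar in communication complexity \cite{KN}. The upper bound
uses resolution of singularities and polynomial approximation in place of
quadratic forms. The different dimensions are then pasted together with
the {\L}ojasiewicz inequality, as is usual in this subject
\cite{Br91,ABR}.

We work over $\RR$. The lower bound for polynomial inequalities is valid
over every real closed field, but our proof of the upper bound uses the
Stone--Weierstrass theorem and does not extend in that way.

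Section~\ref{sect:basic} contains definitions and two preliminary lemmas,
and the two bounds are proved in Section~\ref{sect:tbar}. In
Section~\ref{sect:formulas} we compare unions of basic sets with
descriptions of other shapes.

\section{Basic sets and signs}\label{sect:basic}

We write $\FF_2$ for the field with two elements and
$\langle\,\cdot\,,\cdot\,\rangle$ for the standard bilinear form on
$\FF_2^m$. Analytic means real analytic.

The following standard example shows why unions are needed at all.

\begin{example}\label{ex:quadrants}
The set $\{x\le0\}\cup\{y\le 0\}\subset\RR^2$ is not basic closed. Indeed,
let $g_1,\dots,g_q$ be non-zero polynomials. If $L$ is large and then
$s>0$ is small, each $g_i$ has the same sign as one of its terms at all
four points $(\pm s,\pm s^L)$. So the product of its four signs is $+1$.
If the $g_i$ are all non-negative at three of the points, they are
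therefore all positive at the fourth.
\end{example}

\subsection{The invariants}\label{subsect:invariants}

\begin{definition}\label{def:basic}
A subset of $\RR^N$ is \emph{basic closed} if it has the form
\[
\{x\in\RR^N\mid g_1(x)\ge0,\dots,g_q(x)\ge0\}
\]
with $g_1,\dots,g_q$ polynomials. It is \emph{analytically basic closed}
if it has this form with $g_1,\dots,g_q$ analytic on $\RR^N$.
\end{definition}

Every algebraic set, including the empty set, is the zero set of a
polynomial $z\ge0$. It is therefore basic closed, being given by the
single inequality $-z\ge0$.

\begin{definition}\label{def:tbar}
For a closed semi-algebraic set $S\subseteq\RR^N$, let $\tau(S)$ be the
least $t\ge1$ such that $S$ is a union of $t$ basic closed sets. Define
$\tau_\an(S)$ in the same way using analytically basic closed sets. For an
algebraic set $V$, let $\bar t(V)$ be the supremum of $\tau(S)$ over
closed semi-algebraic $S\subseteq V$. Finally, let $\bar t(n)$ be the
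supremum of $\bar t(V)$ over all real algebraic sets with $\dim V\le n$.
\end{definition}

Clearly $\tau_\an(S)\le\tau(S)$. A semi-algebraic set has the same
dimension as its Zariski closure, so $\bar t(n)$ is also the supremum of
$\tau(S)$ over closed semi-algebraic sets with $\dim S\le n$.

\subsection{Signs along a polynomial map}\label{subsect:signs}

Order the exponents $a\in\NN_0^k$ by declaring $a<b$ if $a_i<b_i$ at the
last index $i$ where they differ. This is a well-ordering compatible with
addition. If $g$ is a non-zero analytic germ at $0\in\RR^k$, let
$\sgn g\in\{\pm1\}$ be the sign of the coefficient of the least monomial
that occurs in its Taylor series, and put $\sgn 0=0$. Then $\sgn$ is
multiplicative.

\begin{definition}\label{def:signalong}
Let $\varphi\colon\RR^k\to\RR^N$ be a polynomial map and let $f$ be
analytic on $\RR^N$. The \emph{sign of $f$ along $\varphi$} is
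$\sgn_\varphi f=\sgn(f\circ\varphi)$.
\end{definition}

\begin{lemma}\label{lem:point}
If $f_1,\dots,f_q$ are analytic on $\RR^N$, there is a point $x\in\RR^N$
such that $f_j(x)$ has sign $\sgn_\varphi f_j$ for every $j$.
\end{lemma}

\begin{proof}
Put $w=(1,L,\dots,L^{k-1})$ for a positive integer $L$. If $a<b$ and $i$
is the last index where they differ, then
\[
w\cdot(b-a)\ge L^{i-1}-\sum_{l<i}a_lL^{l-1},
\]
which is positive once $L>a_1+\dots+a_k$. So if $ct^a$ is the least term
of a non-zero germ $g$ and $L$ is large, then
$g(s,s^L,\dots,s^{L^{k-1}})=cs^{w\cdot a}(1+O(s))$. Choose $L$ large
enough for all the non-zero germs $f_j\circ\varphi$, and take
$x=\varphi(s,s^L,\dots,s^{L^{k-1}})$ with $s>0$ small.
\end{proof}

\begin{definition}\label{def:enters}
Suppose that $A\subseteq\RR^N$ is defined by a Boolean combination of
finitely many sign conditions on analytic functions on $\RR^N$. We say
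that $\varphi$ \emph{enters} $A$ if this Boolean combination is satisfied
by the signs along $\varphi$.
\end{definition}

Apply Lemma~\ref{lem:point} to all the functions that occur in the
descriptions of two such sets $A\subseteq A'$. It shows that if $\varphi$
enters $A$ then it enters $A'$. In particular
Definition~\ref{def:enters} does not depend on the description of $A$,
and $\varphi$ enters a finite union if and only if it enters one of the
members.

The next example contains the mechanism behind our lower bound.

\begin{example}\label{ex:umbrella}
The map $\psi(u,v)=(u^2,v,uv)$ takes values in the Whitney umbrella
$z^2=xy^2$. The four maps $\psi(\pm u,\pm v)$ are distinguished by the
signs of $y$ and $z$ along them, yet they have the same restriction
$\chi(u)=(u^2,0,0)$ to $v=0$. A function that is negative along $\chi$ is
negative along all four. So if any one of them enters a basic closed set,
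$\chi$ enters it too. This fails for strict inequalities: $\psi$ enters
$\{y>0\}$ and $\chi$ does not.
\end{example}

\subsection{Extending inequalities}\label{subsect:extending}

A \emph{positive formula} $\Phi(h_1,\dots,h_q)$ is one built from the
polynomial inequalities $h_j\ge0$ using only ``and'' and ``or''.

We use the {\L}ojasiewicz inequality in the following form
\cite[Proposition~2.6.2 and Theorem~2.6.6]{BCR}. Let $\theta$ and $z$ be
continuous semi-algebraic functions on a closed semi-algebraic set $S$,
and suppose that $\theta$ vanishes wherever $z$ does. Then $\theta^p=wz$
for some integer $p\ge1$ and some continuous semi-algebraic function $w$
on $S$. Moreover any such $w$ is bounded in absolute value by a
polynomial.

\begin{lemma}\label{lem:extend}
Let $S\subseteq\RR^N$ be closed and semi-algebraic, and let
$Z\subseteq\RR^N$ be algebraic. Suppose that $S\cap Z$ is defined by a
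positive formula $\Phi(h_1,\dots,h_q)$. Then there are polynomials
$h_1',\dots,h_q'$ such that the set $S'$ defined by
$\Phi(h_1',\dots,h_q')$ satisfies
\[
S\subseteq S'\quad\text{and}\quad S'\cap Z=S\cap Z.
\]
\end{lemma}

\begin{proof}
Let $F\colon\RR^q\to\RR$ be obtained from $\Phi$ by reading ``and'' as
$\min$ and ``or'' as $\max$. Thus $\Phi(h)$ holds exactly where
$F(h)\ge0$. Let $z\ge0$ be a polynomial with zero set $Z$. The function
$\theta=\max(0,-F(h))$ vanishes on $S\cap Z$, so $\theta^p=wz$ on $S$ as
above. Multiplying by $\theta$ if necessary, we may assume that $p$ is
odd. Choose a polynomial $\Lambda$ with $w\le\Lambda$ on $S$, and put
\[
h_j'=h_j^p+\Lambda z.
\]
Since $\min$ and $\max$ commute with increasing functions,
$F(h')=F(h)^p+\Lambda z$. On $S$ this is at least
$-\theta^p+\Lambda z\ge0$. On $Z$ it has the same sign as $F(h)$.
\end{proof}

\section{The number of basic closed sets}\label{sect:tbar}

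\subsection{Trees of charts}\label{subsect:trees}

In this section we fix $n\ge1$ and construct a subset of $\RR^{n+1}$ that
needs many basic closed pieces.

\begin{definition}\label{def:chart}
A \emph{chart of dimension $k$}, where $1\le k\le n$, is a polynomial map
$\RR^k\to\RR^{n+1}$ whose components generate the field
$\RR(t_1,\dots,t_k)$ over $\RR$.
\end{definition}

The restriction of a chart to a hyperplane need not be birational onto
its image. In fact it can be anything.

\begin{lemma}\label{lem:lift}
Let $2\le k\le n$ and let $\chi\colon\RR^{k-1}\to\RR^{n+1}$ be a
polynomial map. Then there is a chart $\psi$ of dimension $k$ with
$\psi(t_1,\dots,t_{k-1},0)=\chi(t_1,\dots,t_{k-1})$.
\end{lemma}

\begin{proof}
We have to choose each $\psi_i$ in the real affine space
$A_i=\chi_i+t_k\RR[t_1,\dots,t_k]$. The differential of $\psi_i$ at the
point $(0,\dots,0,1)$ can be prescribed freely, by adding $t_k$ times an
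affine linear function that vanishes there. Choose $\psi_1,\dots,\psi_k$
with independent differentials at this point. They are then algebraically
independent, so $K=\RR(t_1,\dots,t_k)$ is a finite separable extension of
$\RR(\psi_1,\dots,\psi_k)$. Hence there are only finitely many
intermediate fields.

A subfield containing $A_{k+1}$ contains the differences $t_k$ and
$t_kt_i$ of its elements. So every intermediate field other than $K$
meets $A_{k+1}$ in a proper affine subspace, possibly empty. Finitely
many proper affine subspaces cannot cover a real affine space, so we can
choose $\psi_{k+1}\in A_{k+1}$ with $\RR(\psi_1,\dots,\psi_{k+1})=K$. For
$i>k+1$ take $\psi_i=\chi_i$.
\end{proof}

Let $\varphi$ be a chart of dimension $m<n$ with $\varphi(0)=0$. Choose
distinct real numbers $r_h$, indexed by $h\in\FF_2^m$, and put
$P(u)=\prod_h(u-r_h)$. Write the coordinates on $\RR^{m+1}$, in order, as
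$u,v_1,\dots,v_m$. By Lemma~\ref{lem:lift} we can fix a chart $\psi$ of
dimension $m+1$ such that
\begin{equation}\label{eq:fold}
\psi(u,v_1,\dots,v_{m-1},0)=\varphi\bigl(P(u)^2,v_1^2,\dots,v_{m-1}^2\bigr).
\end{equation}

\begin{definition}\label{def:children}
The \emph{children} of $\varphi$ are the $4^m$ maps
\[
\varphi_{h,e}(u,v)=\psi\bigl(r_h+u,(-1)^{e_1}v_1,\dots,(-1)^{e_m}v_m\bigr),
\qquad h,e\in\FF_2^m.
\]
The child $\varphi_{h,e}$ is \emph{accepted} if $\langle h,e\rangle=0$,
and \emph{rejected} otherwise.
\end{definition}

Each child is a chart of dimension $m+1$ and sends $0$ to $0$. The number
of accepted children is
\begin{equation}\label{eq:accepted}
2^m+(2^m-1)2^{m-1}=2^{m-1}(2^m+1).
\end{equation}

\begin{lemma}\label{lem:children}
The children of $\varphi$ have the following properties.
\begin{enumerate}
\item[(i)] If $f$ is analytic and $\sgn_\varphi f\neq0$, then $f$ has sign
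$\sgn_\varphi f$ along every child.
\item[(ii)] If $(h,e)\neq(h',e')$, then some polynomial is positive along
$\varphi_{h,e}$ and negative along $\varphi_{h',e'}$.
\item[(iii)] If $B$ is analytically basic closed and no rejected child
enters $B$, then at most $2^m$ children enter $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $ct^a$ be the least term of $g=f\circ\varphi$. By \eqref{eq:fold},
the restriction of $f\circ\varphi_{h,e}$ to $v_m=0$ is
\[
g\bigl(P(r_h+u)^2,v_1^2,\dots,v_{m-1}^2\bigr).
\]
Now $P(r_h+u)^2=\gamma u^2+O(u^3)$ with $\gamma>0$. So the least term of
the restriction is
$c\gamma^{a_1}u^{2a_1}v_1^{2a_2}\cdots v_{m-1}^{2a_m}$. Monomials without
$v_m$ precede those with $v_m$, so this is also the least term of
$f\circ\varphi_{h,e}$.

(ii) If $e_i\neq e_i'$ for some $i$, put $w=(-1)^{e_i}v_i$. Otherwise
$h\neq h'$, and we put $w=(r_h-r_{h'})(2u-r_h-r_{h'})$. In either case
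$w$ has sign $+1$ after the substitution that defines $\varphi_{h,e}$,
and sign $-1$ after the one that defines $\varphi_{h',e'}$. Since $\psi$
is a chart, there are polynomials $f_1$ and $f_2$ with
$f_2\circ\psi\neq0$ and $f_1\circ\psi=w\cdot(f_2\circ\psi)$. Then
$(f_1f_2)\circ\psi=w\cdot(f_2\circ\psi)^2$, so $f_1f_2$ is as required.

(iii) Let $B=\{g_1\ge0,\dots,g_q\ge0\}$. A function with
$g_j\circ\psi=0$ imposes no condition on the children. For each of the
other $j$, expand $g_j\circ\psi$ in powers of $v_1,\dots,v_m$. The
coefficients are analytic functions of $u$ on the whole of $\RR$. Let
$c_j(u)v^{a_j}$ be the least term whose coefficient is not identically
zero. By the identity theorem, the germ of $c_j$ at every $r_h$ is
non-zero. Therefore the sign of $g_j$ along $\varphi_{h,e}$ is
\[
(-1)^{\langle a_j,e\rangle}\sgn c_j(r_h+u)\neq0,
\]
where $a_j$ is read modulo $2$. The important point is that $a_j$ does
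not depend on $h$.

Let $U\subseteq\FF_2^m$ be the subspace orthogonal to all these $a_j$. For
each $h$, the set of $e$ such that $\varphi_{h,e}$ enters $B$ is the
solution set of a system of equations
$\langle a_j,e\rangle=\text{constant}$. So it is empty or a coset of $U$.
If it is a coset, then by hypothesis $\langle h,\cdot\,\rangle$ vanishes
on it, and hence $h\in U^\perp$. The number of children that enter $B$ is
therefore at most $|U^\perp|\,|U|=2^m$.
\end{proof}

Thus one basic closed set that avoids the rejected children accounts for
a proportion at most $2/(2^m+1)$ of the accepted ones. We now repeat the
construction in every dimension.

\begin{theorem}\label{thm:lower}
For each $n\ge1$ there are a compact semi-algebraic set
$S\subset\RR^{n+1}$, equal to the closure of its interior, and an
algebraic set $V\subset\RR^{n+1}$ with $\dim V\le n$, such that
\[
\tau_\an(S)\ \ge\ \tau_\an(S\cap V)\ \ge\ \prod_{m=1}^{n-1}\frac{2^m+1}{2}.
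\]
\end{theorem}

\begin{proof}
We form a finite rooted tree of charts. The root is
$t\mapsto(t,0,\dots,0)$, and we regard it as accepted. Every accepted node
of dimension less than $n$ is given its children, as in
Definition~\ref{def:children}. Rejected nodes are given no children. Call
the accepted nodes of dimension $n$ \emph{final}. By \eqref{eq:accepted},
the number of final nodes is
\begin{equation}\label{eq:final}
\prod_{m=1}^{n-1}2^{m-1}(2^m+1).
\end{equation}

Let $\alpha$ be final and $\beta$ rejected. They are distinct and neither
has children. So the paths from the root to $\alpha$ and to $\beta$ pass
through two different children of some node. By
Lemma~\ref{lem:children}(ii), followed by repeated use of
Lemma~\ref{lem:children}(i), there is a polynomial $f_{\alpha\beta}$ that
is positive along $\alpha$ and negative along $\beta$. Define $S$ to be the
closure of the bounded open set
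\[
\Omega=\bigcup_{\alpha\text{ final}}
\bigl\{x\bigm| \|x\|^2<1\text{ and }f_{\alpha\beta}(x)>0
\text{ for all rejected }\beta\bigr\}.
\]
Every final node $\alpha$ enters $\Omega$, since $\alpha(0)=0$, and so it
enters $S$. On the other hand, for each rejected $\beta$ we have
$S\subseteq\bigcup_\alpha\{f_{\alpha\beta}\ge0\}$, so $\beta$ does not
enter $S$.

Each final node has $n+1$ components, which are polynomials in $n$
variables. So some non-zero polynomial vanishes on its image. Let $V$ be
the union of the zero sets of these polynomials. Then $\dim V\le n$ and
every final node enters $S\cap V$. As $V$ is basic closed,
$\tau_\an(S)\ge\tau_\an(S\cap V)$.

Now let $B\subseteq S\cap V$ be analytically basic closed. No rejected
node enters $B$. If a node does not enter $B$, then one of the functions
defining $B$ is negative along it, and by Lemma~\ref{lem:children}(i)
none of its children enters $B$. If an accepted node of dimension $m<n$
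does enter $B$, then by Lemma~\ref{lem:children}(iii) at most $2^m$ of its
children do. Hence at most $\prod_{m=1}^{n-1}2^m$ final nodes enter $B$.

If $S\cap V$ is a finite union of such sets $B$, then every final node
enters one of them. Comparison with \eqref{eq:final} gives the result.
\end{proof}

The maps and polynomials above can all be chosen with rational
coefficients, since Lemma~\ref{lem:lift} holds over $\QQ$ with the same
proof. For a fixed number of inequalities of fixed degree, the existence
of a representation with $t$ pieces is a first-order statement. So by the
Tarski--Seidenberg principle the lower bound for $\tau$ holds over every
real closed field.

\subsection{Normal crossing arrangements}\label{subsect:arrangements}

For the upper bound we first cover a set of dimension $k$ away from a
subset of smaller dimension. This is a birational problem, so we may solve
it on a smooth compact model.

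In this section $X$ denotes a smooth projective variety over $\RR$ of
pure dimension $k\ge1$. It need not be connected, but we assume that each
irreducible component has a real point. The real points are then Zariski
dense, and $X(\RR)$ is a compact manifold.

\begin{definition}\label{def:arrangement}
An \emph{arrangement} on $X$ is a finite family $\cD$ of smooth divisors,
possibly empty or disconnected, such that at each point the local
equations of the members through that point form part of a regular system
of parameters. We write $|\cD|$ for their union. The \emph{depth} of a
point is the number of members that contain it. A \emph{region} is a union
of connected components of $X(\RR)\setminus|\cD|$.
\end{definition}

An arrangement may have any number of members. The following standard
barycentric construction reduces this number to $k$.

\begin{lemma}\label{lem:barycentric}
Let $\cD$ be an arrangement on $X$. There are a birational morphism
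$\pi\colon X'\to X$ of smooth projective varieties and an arrangement
$\cE=(E_1,\dots,E_k)$ on $X'$ such that $\pi$ is an isomorphism over
$X\setminus|\cD|$, $|\cE|=\pi^{-1}(|\cD|)$, and every point of $\pi(E_c)$
has depth at least $c$.
\end{lemma}

\begin{proof}
Let $Y_c$ be the reduced subvariety of points of depth at least $c$. Blow
up $Y_k$, then the strict transform of $Y_{k-1}$, and so on down to $Y_2$.
For $c\ge2$ let $E_c$ be the strict transform in $X'$ of the exceptional
divisor that comes from $Y_c$. Let $E_1$ be the strict transform of
$|\cD|$.

The assertions can be checked \'etale locally, so we may suppose that
$\cD$ consists of $r$ coordinate hyperplanes in affine space. The
blow-ups are then toric, and correspond to star subdivisions
\cite[Section~3.3]{CLS}. Together they give the barycentric subdivision
of the cone on the basis vectors $\varepsilon_1,\dots,\varepsilon_r$.
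Its rays are generated by the vectors $\sum_{i\in I}\varepsilon_i$ for
$\emptyset\neq I\subseteq\{1,\dots,r\}$. Its cones correspond to chains of
subsets $I$, and they are unimodular. So $X'$ is smooth and its toric
divisors cross normally. The divisor $E_c$ is the union of those with
$|I|=c$. These are disjoint, because a chain contains at most one subset
of each size, so $E_c$ is smooth.
\end{proof}

We say that an inclusion between subsets of $X(\RR)$ holds
\emph{generically} if it holds outside a nowhere dense Zariski closed
subset of $X$. A \emph{piece} is a set $\{a_1>0,\dots,a_q>0\}$, where
$q\le k+1$ and the $a_i$ are rational functions on $X$. Pieces are only
considered generically, so they are the same on $X$ and on $X'$.

\begin{proposition}\label{prop:pieces}
Let $T$ be a region of an arrangement $\cD$ on $X$. Let
$Q\subseteq X(\RR)$ be a compact set whose points have depth at most $r$,
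where $r\le k$. Then there is a family of at most
\[
\sum_{i=0}^r(k-i+1)2^i
\]
pieces, each generically contained in $T$, whose union generically
contains $T\cap Q$.
\end{proposition}

\begin{proof}
We use induction on $r$, starting from $r=-1$, where $Q$ is empty.

Let $r\ge0$. Using Lemma~\ref{lem:barycentric}, replace $X$ and $\cD$ by
$X'$ and $\cE$, and replace $T$ and $Q$ by their preimages in $X'(\RR)$.
Now $Q$ does not meet $E_c$ for $c>r$. Put $Y=E_1\cap\dots\cap E_r$, with
$Y=X$ if $r=0$. Then $Y(\RR)$ is empty or a compact manifold of dimension
$k-r$, and the points of $Q\setminus Y$ have depth less than $r$. It is
enough to find at most $(k-r+1)2^r$ pieces in $T$ that cover $T\cap W$,
for some open neighbourhood $W$ of $Y\cap Q$ in $X(\RR)$. The induction
hypothesis can then be applied to $Q\setminus W$.

At a point of $Y\cap Q$, extend local equations $u_1,\dots,u_r$ of
$E_1,\dots,E_r$ to a regular system of parameters. A small open cube in
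these coordinates will be called a \emph{box}. We take it so small that it
misses $E_c$ for $c>r$, and that $u_c$ generates the ideal of $E_c$ at
each of its points for $c\le r$. For $e\in\{\pm1\}^r$, the
\emph{$e$-orthant} of the box is its subset
$\{e_1u_1>0,\dots,e_ru_r>0\}$. It is connected and misses $|\cE|$, so it
either lies in $T$ or is disjoint from $T$. Every point of $T$ in the box
belongs to an orthant.

Triangulate $Y(\RR)$. For each simplex $\sigma$ let $H_\sigma$ be the
closed star of its barycentre in the second barycentric subdivision. These
stars cover $Y(\RR)$, and those of distinct simplices of the same
dimension are disjoint. We retain only the simplices for which $H_\sigma$
meets $Q$. If the triangulation is fine enough, each retained $H_\sigma$
lies in a box $O_\sigma$, whose coordinates we call $u_{\sigma,c}$. Choose
compact neighbourhoods $K_\sigma\subset O_\sigma$ of $H_\sigma$ in
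$X(\RR)$ that are still disjoint for simplices of the same dimension.

There are at most $k-r+1$ possible dimensions. Fix one, and let $\cF$ be
the set of retained simplices of that dimension. We shall construct $2^r$
pieces for $\cF$.

Embed $X$ in a projective space and remove the quadric $\sum x_i^2=0$.
This leaves a dense affine open subset $X_0$ that contains $X(\RR)$. Fix
$c\le r$, and let $g_1,\dots,g_s$ generate the ideal of $E_c$ in
$\RR[X_0]$. On the disjoint union $K=\bigcup_{\sigma\in\cF}K_\sigma$ there
are continuous functions $\lambda_j$, with no common zero, such that
$g_j=\lambda_ju_{\sigma,c}$ on $K_\sigma$. By the Stone--Weierstrass
theorem we can approximate $\lambda_j$ by $\mu_j\in\RR[X_0]$ so closely
that $\sum_j\mu_j\lambda_j>0$ on $K$. Then
\[
a_c=\sum_j\mu_jg_j
\]
has the same sign as $u_{\sigma,c}$ on $K_\sigma$, for every
$\sigma\in\cF$.

For $e\in\{\pm1\}^r$, let $\cF_e$ consist of the $\sigma\in\cF$ such that
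the $e$-orthant of $O_\sigma$ lies in $T$. The compact sets
\[
\bigcup_{\sigma\in\cF_e}H_\sigma\qquad\text{and}\qquad
X(\RR)\setminus\bigcup_{\sigma\in\cF_e}\operatorname{Int}K_\sigma
\]
are disjoint. By the Stone--Weierstrass theorem again, some
$b_e\in\RR[X_0]$ is positive on the first and negative on the second. Put
\[
U_e=\{b_e>0,\ e_1a_1>0,\dots,e_ra_r>0\}.
\]
A point of $U_e$ lies in $K_\sigma$ for some $\sigma\in\cF_e$, and hence
in the $e$-orthant of $O_\sigma$. So $U_e\subseteq T$.

Conversely, for each $\sigma\in\cF$ there is an open neighbourhood
$W_\sigma\subseteq K_\sigma$ of $H_\sigma$ on which $b_e>0$ for all $e$
with $\sigma\in\cF_e$. A point of $T\cap W_\sigma$ lies in the $e$-orthant
of $O_\sigma$ for some $e$. Then $\sigma\in\cF_e$, so the point lies in
$U_e$.

We do this for each dimension, and take $W$ to be the union of all the
$W_\sigma$.
\end{proof}

Put
\[
M(k)=\sum_{i=0}^k(k-i+1)2^i=2^{k+2}-k-3.
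\]

\begin{corollary}\label{cor:generic}
Let $V\subseteq\RR^N$ be an algebraic set of dimension $k\ge1$ and let
$S\subseteq V$ be semi-algebraic. Then there is an algebraic set
$Z\subset V$ with $\dim Z<k$ such that $S\cup Z$ is a union of at most
$M(k)$ basic closed sets, each defined by at most $k+2$ inequalities.
\end{corollary}

\begin{proof}
Fix polynomials that describe $S$. From $\operatorname{Spec}\RR[V]$ remove
the singular locus and the components of dimension less than $k$. On each
remaining component, remove also the zeros of those of the fixed
polynomials that do not vanish identically on it. What is left is a smooth
quasi-projective variety $V^\circ$ of pure dimension $k$ with Zariski dense
real points. The fixed polynomials have locally constant signs on
$V^\circ(\RR)$.

By Hironaka's theorem \cite{Hir}, $V^\circ$ is the complement of an
arrangement in a smooth projective variety $X$. The set
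$T=S\cap V^\circ(\RR)$ is a region. By Proposition~\ref{prop:pieces}, with
$Q=X(\RR)$ and $r=k$, it is generically the union of at most $M(k)$ pieces.
We may assume that there is at least one piece, since $\{-1>0\}$ is
available.

If one of the rational functions involved vanishes identically on a
component of $X$, change it to $-1$ on that component. This does not alter
the pieces. Each function is now a quotient $f_1/f_2$ of polynomials that
do not vanish identically on any $k$-dimensional component of $V$, and we
may replace it by $f_1f_2$. In this way we get an algebraic set
$Z\subset V$ with $\dim Z<k$, and polynomials $g_{il}$ with no zeros on
$V\setminus Z$, such that
\[
S\setminus Z=\bigcup_i\{x\in V\setminus Z\mid g_{il}(x)>0\text{ for all }l\}.
\]
Here $i$ takes between $1$ and $M(k)$ values, and $l$ takes at most $k+1$.
If $z\ge0$ is a polynomial with zero set $Z$, then
\[
S\cup Z=\bigcup_i\{x\in V\mid z(x)g_{il}(x)\ge0\text{ for all }l\}.
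\]
The condition $x\in V$ costs one further inequality.
\end{proof}

It remains to remove the unwanted part of $Z$, and this is what
Lemma~\ref{lem:extend} does.

\begin{theorem}\label{thm:upper}
Let $S\subseteq\RR^N$ be a closed semi-algebraic set with $\dim S\le n$.
Then
\[
S=S_0\cap S_1\cap\dots\cap S_n,
\]
where $S_k$ is a union of at most $M(k)$ basic closed sets, each defined
by at most $k+2$ inequalities. In particular
$\tau(S)\le\prod_{k=1}^nM(k)$.
\end{theorem}

\begin{proof}
If $n=0$ then $S$ is finite, so it is algebraic and is defined by one
inequality. Let $n\ge1$ and let $V$ be the Zariski closure of $S$. If
$\dim V<n$ we use induction and take $S_n=\RR^N$.

Otherwise, let $Z$ be given by Corollary~\ref{cor:generic} and put
$S_n=S\cup Z$. By induction, $S\cap Z$ is defined by a positive formula
of the required shape with factors numbered $0,\dots,n-1$. By
Lemma~\ref{lem:extend}, a formula of the same shape defines a set
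$S'=S_0\cap\dots\cap S_{n-1}$ with $S\subseteq S'$ and
$S'\cap Z=S\cap Z$. Then
\[
S'\cap S_n=S\cup(S'\cap Z)=S.
\]
The last assertion follows by distributing the intersection over the
unions, since $M(0)=1$.
\end{proof}

We can now answer Question~\ref{qu:main}.

\begin{corollary}\label{cor:main}
For all $n\ge1$,
\[
2^{(n-1)(n-2)/2}\le\prod_{m=1}^{n-1}\frac{2^m+1}{2}\le\bar t(n)
\le\prod_{k=1}^n(2^{k+2}-k-3)\le2^{n(n+5)/2}.
\]
Both $\bar t(n)$ and $\bar t(\RR^n)$ are $2^{n^2/2+O(n)}$.
\end{corollary}

\begin{proof}
The inner inequalities are Theorem~\ref{thm:lower}, applied to $S\cap V$,
and Theorem~\ref{thm:upper}. The outer ones follow from
$(2^m+1)/2\ge2^{m-1}$ and $M(k)\le2^{k+2}$. For $n\ge2$,
Theorem~\ref{thm:lower} with $n-1$ in place of $n$ gives
$2^{(n-2)(n-3)/2}\le\bar t(\RR^n)\le\bar t(n)$.
\end{proof}

The two bounds differ by a factor of at most $16$ in each dimension.

\begin{question}\label{qu:linear}
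Does $\frac1n\bigl(\log_2\bar t(n)-\frac12n^2\bigr)$ have a limit, and if
so what is it?
\end{question}

By Corollary~\ref{cor:main}, every limit point lies between $-3/2$ and
$5/2$.

\section{Formulas of other shapes}\label{sect:formulas}

A union of basic closed sets is a positive formula in disjunctive normal
form. It is natural to ask whether the cost found in
Theorem~\ref{thm:lower} comes from allowing only non-strict inequalities,
or from insisting on this normal form as well. Theorem~\ref{thm:upper}
shows that non-strict inequalities alone are much cheaper.

\begin{corollary}\label{cor:formula}
Every closed semi-algebraic set of dimension at most $n$ is defined by a
positive formula with at most $(n+1)2^{n+3}$ occurrences of inequalities.
\end{corollary}

\begin{proof}
The formula in Theorem~\ref{thm:upper} has at most
$\sum_{k=0}^n(k+2)2^{k+2}=(n+1)2^{n+3}$ of them.
\end{proof}

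The outer intersection in that formula cannot be made much shorter without
making the unions much longer.

\begin{corollary}\label{cor:tradeoff}
Suppose that the set $S\cap V$ of Theorem~\ref{thm:lower} is an
intersection of $q$ sets, each of which is a union of at most $t$
analytically basic closed sets. Then
\[
q\log_2t\ge\tfrac12(n-1)(n-2).
\]
\end{corollary}

\begin{proof}
Distributing gives $\tau_\an(S\cap V)\le t^q$.
\end{proof}

So if each factor is to be a union of $2^{O(n)}$ basic closed sets, then
the number of factors must in general grow linearly with $n$, as it does
in Theorem~\ref{thm:upper}.

\end{document}
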